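\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\K}{\overline K}
\newcommand{\LL}{\mathbf L}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\title[Acyclicity theorem for measure-preserving homeomorphisms]
{Acyclicity theorem for measure-preserving homeomorphisms of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57S05; Secondary 20J06, 58C35}
\keywords{Measure-preserving homeomorphism, acyclic group, plus construction, iterated wreath product}

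\begin{document}

\begin{abstract}
We show that for $n\ge6$ the group of compactly supported homeomorphisms of $\R^n$ which preserve a good Radon measure is acyclic as a discrete group. This is the measure-preserving counterpart of Mather's theorem. In these dimensions it extends Fathi's perfectness theorem from degree one to all degrees.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the homology of groups of measure-preserving homeomorphisms, regarded as discrete groups. Suppose $M$ is a connected $n$-manifold and $\mu$ is a good Radon measure on $M$, that is, one which has no atoms and is positive on nonempty open sets. Let $\HH_c(M)$ denote the group of compactly supported homeomorphisms and $\HH_c(M;\mu)$ the subgroup preserving $\mu$. The selection theorems of A.~Fathi \cite{Fa} and R.~Berlanga \cite{Be} and the extension theorems of Fathi and T.~Yagasaki \cite{Ya} show that $\mu$ has little effect on the local topology of the group. For instance, $\HH_c(M;\mu)$ is locally contractible in the Whitney topology \cite{Ya}.

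Much less is known on the algebraic side. J.~Mather \cite{Ma} proved that $\HH_c(\R^n)$ is acyclic, and this is the local input for W.~Thurston's computation of the homology of homeomorphism groups \cite{Th}. Mather's proof compresses a ball into itself, which is impossible in the presence of an invariant measure. Fathi \cite{Fa} overcame this difficulty in degree one: the group $\HH_c(\R^n;\mu)$ is perfect for $n\ge3$. For $n=2$ it is not perfect, by the work of D.~Cristofaro-Gardiner, V.~Humili\`ere and S.~Seyfaddini \cite{CHS}. We know of no computation in the literature in degree at least two. (See \cite{Mc2} for the smooth case and \cite{Na} for a survey.) Our main result determines all the homology groups in high dimensions.

\begin{theorem}\label{main}
Suppose $n\ge6$ and $\mu$ is a good Radon measure on $\R^n$, of finite or infinite total mass. Then
\[ H_q\big(\HH_c(\R^n;\mu);\Z\big)=0\qquad(q\ge1). \]
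The same holds for every direct product of such groups.
\end{theorem}

We do not settle the dimensions $3$, $4$ and $5$. The bound $n\ge6$ comes from general position in Lemma~\ref{cube}.

Theorem~\ref{main} is proved by induction on the degree, together with the statement that homology does not depend on the available volume. Let $G(N)$ be the group of those elements of $\HH_c(N;\mu)$ which are compactly isotopic to the identity. Let $\NN$ be the class of manifolds $((0,1)^{n-1}-L)\times(0,1)$, where $L$ is a finite graph, and let $N^a$ be the copy of $N\in\NN$ of volume $a$ described in Section~3.3.

\begin{theorem}\label{volume}
Suppose $n\ge6$, $(N_t)_t$ is any family in $\NN$ and $0<a_t<b_t\le\infty$. Then the inclusion $\prod_tG(N_t^{a_t})\subset\prod_tG(N_t^{b_t})$ induces an isomorphism on homology.
\end{theorem}

The idea of the proof is as follows. The group acts on a contractible poset of \emph{towers}. A tower is a nested system of rigid boxes converging to a Cantor set which carries almost all of the volume. Its stabilizer is an extension of a group of tree automorphisms by an infinite product of groups of manifolds with holes. We show that the tree group is acyclic, and that it has no homology with coefficients in the modules which record the braiding of the holes. The classes which survive are carried by a very small volume, and to these an infinite repetition applies.

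Several of the tools have well-known ancestors. The repetition in balls of summable volume is Fathi's version of Mather's argument. Decompositions along infinite sequences of shells are used in \cite{Mc1}, and complexes of tethers and of objects in general position in \cite{HV,MN}. Proposition~\ref{displace} is an analogue of G.~Carlsson's theorem on the $K$-theory of products \cite{Ca}. The averaging in Section~5 is in the spirit of M.~Gromov's vanishing theorems \cite{Gr}. The functor arguments go back to \cite{EM,DP}; see also \cite{CEF} for the decomposition in Lemma~\ref{poly}.

The plan of the paper is the following. Section~2 contains facts on the homology of infinite products. In Section~3 we collect the geometric lemmas and reduce Theorem~\ref{main} to Theorem~\ref{volume}. Section~4 treats manifolds with holes, and Section~5 treats groups of tree automorphisms. In Section~6 we introduce towers and complete the induction.

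\section{Fundamental facts on homology of products}

\subsection{Conventions}

Groups are discrete and homology is integral. Spaces are replaced by Kan complexes before infinite products are formed. A connected space is \emph{acyclic below $q$} if $H_i=0$ for $0<i<q$. The norm $|z|$ of a simplicial chain is its $\ell^1$-norm, and a family of chains is \emph{bounded} if their norms are. The product of pairs $(X_t,X_t')$ means $(\prod X_t,\prod X'_t)$.

In Sections~5 and~6 we fix a nonprincipal ultrafilter on $\mathbb N$. An \emph{internal} object is an ultraproduct of ordinary objects, and a \emph{standard} number is an ordinary one. Finite sets, sequences, products and inductions are then understood internally unless they are called standard. Homology, however, is always the ordinary homology of the underlying abstract group or simplicial set. An internal product is a filtered colimit of ordinary products. Hence our results on the homology of products apply to internal products.

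\subsection{Bounded families of cycles}

\begin{lemma}\label{unif}
Suppose $q\ge1$ and $\mathcal X$ is a class of pairs of connected Kan complexes, all of whose products have $H_i=0$ for $i<q$.
\begin{itemize}
\item[(1)] The group $H_q$ of a product over $T_1\sqcup T_2$ is the direct sum of those over $T_1$ and $T_2$.
\item[(2)] The group $H_q$ of a product is the group of bounded families of relative $q$-cycles, modulo boundaries of bounded families.
\item[(3)] The following are equivalent: {\rm(i)} $H_q=0$ for all products; {\rm(ii)} $H_q=0$ for all ultraproducts of sequences; {\rm(iii)} every relative $q$-cycle $z$ of a member of $\mathcal X$ bounds a chain whose norm is bounded in terms of $|z|$.
\item[(4)] There is a constant $C$ such that each member has a linear retraction $e$ of its relative $q$-chains onto its relative $q$-cycles with $|e(\sigma)|\le C$ for every simplex $\sigma$.
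\end{itemize}
\end{lemma}

Taking the $X_t'$ to be points gives the absolute case.

\begin{proof}
(1) is the K\"unneth formula in the lowest degree.

(2) Projection to the factors maps the first group to the second. As functors of a subset of the index set $T$, both groups turn finite disjoint unions into direct sums. So they define sheaves on $\beta T$. At each ultrafilter both stalks are $H_q$ of the ultraproduct.

(3) By (2), (iii) implies (i), and (i) implies (ii) by passing to the colimit. A sequence of counterexamples to (iii) gives a nonzero class in the ultraproduct.

(4) In degrees below $q$ define $h(\sigma)$ inductively as a bounded filling of $\sigma-h\partial\sigma$, using (3). Put $e=1-h\partial$.
\end{proof}

\subsection{Group actions}

The next lemma is immediate from the spectral sequence of a group action.

\begin{lemma}\label{action}
Suppose a group $W$ acts on an acyclic semi-simplicial set with acyclic quotient, and all stabilizers are acyclic below $q$. Then $H_q(W)$ is generated by the images of $H_q$ of the vertex stabilizers.
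\end{lemma}

\section{Groups of measure-preserving homeomorphisms}

From now on $n\ge6$ and $\mu$ is Lebesgue measure. The letter $N$ denotes a connected open subset of $\R^n$, and $G(N)$ consists of the elements of $\HH_c(N;\mu)$ which are isotopic to the identity in $\HH_c(N)$. A \emph{$\mu$-embedding} is an embedding which preserves $\mu$ and the orientation. Embeddings of compact sets are assumed to be defined on a neighborhood.

\subsection{Extension lemmas}

We use the following known results.

\begin{itemize}
\item[(F1)] Two good measures of equal mass on a compact connected manifold, vanishing on the boundary, differ by a homeomorphism isotopic to the identity rel boundary \cite{OU}, \cite[Theorem 3.1]{Ya}. On a noncompact connected manifold they differ by a homeomorphism if they also have the same ends of finite measure \cite{BE}. If moreover they have the same null sets, it can be chosen isotopic to the identity rel boundary \cite[Theorem 4.1]{Be}.
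\item[(F2)] Fix a compact set, a closed set $\sigma$ and a neighborhood $U$ of $\sigma$. A homeomorphism supported in the compact set and close enough to the identity agrees near $\sigma$ with one which is compactly isotopic to the identity in $U$. Isotopies of neighborhoods of compact sets extend to ambient isotopies \cite{EK}. Any two orientation-preserving embeddings of a finite disjoint union of balls in $N$ are isotopic \cite{Ki}.
\item[(F3)] A homeomorphism isotopic to the identity in $\HH_c(N)$ is a uniform limit of diffeomorphisms supported in a fixed compact set. If it preserves $\mu$, they can be chosen to preserve $\mu$ \cite{Mu}.
\item[(F4)] If $N$ is simply connected, then $G(N)$ is perfect. Indeed, the mass flow vanishes, and its kernel is perfect \cite{Fa}.
\end{itemize}

If we do not insist on preserving $\mu$, the diffeomorphisms in (F3) can be chosen smoothly isotopic to the identity. They are constructed as products of diffeomorphisms supported in balls, and the isotopy class of each factor can be cancelled in an arbitrarily small ball. Together with \cite[Theorems 3.3 and 4.1]{Fa}, this also shows that our $G(N)$ is the identity component considered by Fathi.

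Suppose $N$ and $N'$ have equal volume and are interiors of compact PL manifolds with connected boundary. We call a $\mu$-embedding $N\to N'$ an \emph{equivalence} if it is isotopic, through embeddings, to a PL homeomorphism. A \emph{core} of $N$ is the complement of an open collar of its end.

\begin{lemma}\label{ext}
\begin{itemize}
\item[(1)] Suppose $h\in\HH_c(N)$ preserves $\mu$ near a closed set $\sigma$ and $N-\sigma$ is connected. Then $h$ is isotopic, rel a neighborhood of $\sigma$, to an element of $\HH_c(N;\mu)$.
\item[(2)] Suppose $e_0,e_1$ are isotopic $\mu$-embeddings of a compact set $C$ in $N$ and $N-e_0(C)$ is connected. Then $ge_0=e_1$ near $C$ for some $g\in G(N)$.
\item[(3)] A family of equivalences $N_t\to N_t'$ induces an isomorphism $H_*(\prod G(N_t))\cong H_*(\prod G(N_t'))$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The measures $h_*\mu$ and $\mu$ agree outside a compact subset of $N-h(\sigma)$. They have equal mass on a compact connected submanifold of $N-h(\sigma)$ containing that subset in its interior. Apply (F1) there.

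(2) Extend the isotopy and apply (1).

(3) By (F1) an equivalence is isotopic to a $\mu$-preserving homeomorphism. By (2) the two induced homomorphisms are conjugate on the elements supported in a given core. Every cycle of the product is supported in cores.
\end{proof}

\subsection{Submanifolds in general position}

\begin{lemma}\label{cube}
Suppose $\sigma_1,\dots,\sigma_m$ are disjoint smooth submanifolds of dimension at most $2$, closed in $N$. For $A\subset\{1,\dots,m\}$ let $G_A=G(N)\cap\HH_c(N-\bigcup_{i\in A}\sigma_i)$. Then
\[ \hocolim_{A\ne\emptyset}BG_A\longrightarrow BG(N) \]
is $(m-1)$-connected. The same holds for products of such diagrams of groups.
\end{lemma}

\begin{proof}
Let $\Delta$ be the flag complex whose vertices of color $i$ are the cosets $gG_{\{i\}}$. Two vertices $gG_{\{i\}}$, $g'G_{\{j\}}$ are adjacent if $i\ne j$ and $g\sigma_i\cap g'\sigma_j=\emptyset$.

(1) Finitely many vertices $g_lG_{\{i_l\}}$ with $i_l\ne i$ have a common neighbor $gG_{\{i\}}$. Start with $g=id$ and treat one $l$ at a time. By (F3) approximate $g_l^{-1}g$ by a $\mu$-preserving diffeomorphism $f$. Perturb $f$ by divergence-free flows until $f\sigma_i\cap\sigma_{i_l}=\emptyset$, and replace $g$ by $g_lf$. A small change on a compact set keeps $g$ in $G(N)$ and preserves the disjointness already obtained.

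(2) A flag complex with $m$ colors and property (1) is $(m-2)$-connected. By induction, the links of the vertices of color $m$ are $(m-3)$-connected. So the inclusion of the subcomplex on the other colors is $(m-2)$-connected. By (1) it is trivial on homotopy groups.

(3) The group $G(N)$ is transitive on the simplices $(g_iG_{\{i\}})_{i\in A}$ with given colors. Approximate $g_i$ by a diffeomorphism $f_i$ with a smooth isotopy $f_i^t$ from the identity. Since $2+2+1<n$, we may assume that the sets $f_i^t\sigma_i$ are disjoint for each $t$. So there is one diffeomorphism, isotopic to the identity, which equals $f_i$ near $\sigma_i$ for all $i\in A$. By (F2), applied in disjoint neighborhoods of the $g_i\sigma_i$, we can replace $f_i$ by $g_i$ here. By Lemma~\ref{ext}\,(1) the resulting homeomorphism can be taken in $G(N)$.

By (3) the homotopy colimit is the Borel construction of $\Delta$, and (2) gives the assertion. Properties (1) and (3) pass to products coordinatewise.
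\end{proof}

\subsection{The induction hypothesis}

For a compact polyhedron $L\subset[0,1/2]\times[0,1]^{n-2}$ of dimension at most $1$ and $0<a\le\infty$, let
\[ N^a=\big((0,a)\times(0,1)^{n-2}-L\big)\times(0,1). \]
Here $L$ is first compressed in the $x_1$-direction into $\{x_1<a\}$, for the smallest $a$ under consideration. By (F1) the pair $(N^b,N^a)$ does not depend on the compression, up to $\mu$-preserving homeomorphism. These manifolds form the class $\NN$. They are simply connected and have one end. For $L=\emptyset$ we write $B^a$, and we call $G(B^a)$ a \emph{ball group}. By the Alexander trick, $G(B^a)=\HH_c(B^a;\mu)$.

Theorem~\ref{volume} says that the following holds for every $k$.
\begin{itemize}
\item[$S(k)$:] $H_q\big(\prod G(N_t^{b_t}),\prod G(N_t^{a_t})\big)=0$ for $q\le k$ and all families $N_t\in\NN$, $a_t<b_t\le\infty$.
\end{itemize}
The statement $S(0)$ is trivial.

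\begin{lemma}\label{swindle}
If $S(k)$ holds, then all products of ball groups are acyclic below $k+1$.
\end{lemma}

\begin{proof}
Assume that they are acyclic below $q\le k$, and take $C$ and $e$ from Lemma~\ref{unif}\,(4). By scaling and Lemma~\ref{unif}, it suffices to show that any family of $q$-cycles $z$ of $G(B^1)$ with $|z|\le C$ is trivial in the homology of the product. We omit the index of this family. All bounds below are uniform in it.

By $S(k)$ there is $C'$ such that for every $\varepsilon>0$ we have $z=z'+\partial w$ with $z'$ in $G(B^\varepsilon)$ and $|z'|,|w|\le C'$. Take $\varepsilon=1/(4C')$. The cycle $z'=e(z')$ is a sum of at most $C'$ cycles of norm at most $C$. Conjugate them into disjoint balls, and repeat the construction inside each of these balls.

The $j$-th step gives a finite family $\mathcal B_j$ of disjoint balls of total volume at most $4^{-j}$, each carrying a cycle of norm at most $C$. Apply Lemma~\ref{unif}\,(2) to all these balls at once. We obtain bounded cycles $y_j$ in $\prod_{D\in\mathcal B_j}G(D)$ such that $y_j-y_{j+1}$ has a bounded filling in this group, and $z-y_1$ has one in $G(B^1)$.

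Choose a row of disjoint balls $D_j\subset B^1$ of volume $3^{-j}$ $(j\ge1)$ converging to an interior point. Place a copy of $(-1)^jy_j$ in $D_j$. This defines a class in $H_q(\prod_jG(D_j))$; let $x$ be its image under $\prod_jG(D_j)\to G(B^1)$. Enclose the sets $D_{2i-1}\cup D_{2i}$ in disjoint balls converging to the same point. Then Lemmas~\ref{ext}\,(2) and~\ref{unif}\,(2) give $x=0$. Enclosing instead the sets $D_{2i}\cup D_{2i+1}$ gives $x=-[z]$.
\end{proof}

\section{Manifolds with holes}

For simply connected $N$ let $Z(N)=BG(N)^+$ be the plus construction. It is simply connected by (F4). The homotopy fiber $\Phi(N)$ of $BG(N)\to Z(N)$ is acyclic. We use a functorial plus construction \cite{BK}.

\subsection{Plus constructions and infinite products}

\begin{proposition}\label{displace}
For any family $N_t\in\NN$, the space $\prod\Phi(N_t^\infty)$ is acyclic.
\end{proposition}

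\begin{proof}
Write $\Phi_t=\Phi(N_t^\infty)$ and assume that all these products are acyclic below $q$.

(1) \emph{Ordered sums.} Write $N^\infty\cong M\times\R$. For a finite ordered set $I$, choose disjoint slabs $M\times J_i$ $(i\in I)$ in the given order. By (F1) we may assume that they have infinite volume, and identify each with $N^\infty$ by a $\mu$-embedding isotopic to the identity. This gives a homomorphism $G(N^\infty)^I\to G(N^\infty)$.

The space of pointed maps from an acyclic space to a simply connected one is contractible. So the homomorphism lifts to a map $\Phi^I\to\Phi$, uniquely up to homotopy. By Lemma~\ref{ext}\,(2), two choices of slabs give conjugate homomorphisms on each core. The space $\Phi$ is the homotopy colimit of the corresponding spaces for the interiors of cores, and $\pi_1\Phi\to G(N^\infty)$ is onto. Hence the two lifts are homotopic on finite subcomplexes. For finite ordered sets $I_t$ we therefore get a well-defined homomorphism
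\[ \Sigma:H_q\Big(\prod_t\Phi_t^{I_t}\Big)\longrightarrow H_q\Big(\prod_t\Phi_t\Big). \]
It is the identity for singletons and is compatible with order-preserving inclusions. By Lemma~\ref{unif}\,(1) it is additive for any partition $I_t=I_t'\sqcup I_t''$.

(2) \emph{The sum does not depend on the orders.} Join two orders on $I_t$ by orders $<_0,\dots,<_p$ such that each step moves one element; here $p$ depends on $t$. Put $p$ copies of $I_t$ in a row, each carrying the given class. Order the $s$-th copy by $<_{s-1}$ for all $s$, or by $<_s$ for all $s$. These two orders of the row agree on the set of moved elements and on its complement, so they give the same sum. Subtract from both sides the sum for the row $<_1,\dots,<_{p-1}$. What remains are the sums for $<_0$ and $<_p$.

(3) Let $(z_t)$ be a bounded family of $q$-cycles. Since $\Phi_t$ is acyclic, $z_t=\sum_{i\in I_t}\pm\partial\tau_{t,i}$ for some simplices $\tau_{t,i}$. Consider the bounded family $x$ of cycles $\pm(-1)^le(d_l\tau_{t,i})$, indexed by $(t,i,l)$. Splitting according to $l$, we see that $\Sigma x$ is the sum of the family $(\pm\partial\tau_{t,i})$. This is zero by Lemma~\ref{unif}\,(2).

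On the other hand, for each $t$ the signed faces split into three sets. Two of them are matched with opposite signs, and the third consists of the $|z_t|$ terms of $z_t$. By (2) the first two cancel. Thus $\Sigma x$ is the class of $(e(z_t))=(z_t)$.
\end{proof}

\subsection{Punctured manifolds}

Suppose $N\in\NN$ and $S\subset N^a$ is finite. We may assume that no two points of $S$ lie on a vertical line, that is, a line in the $x_n$-direction. Choose disjoint thin flat triangles in $N^a$ with apexes at the points of $S$ and bases on the face $x_n=1$. Parametrize each base by $[0,1]$.

Let $J\subset[0,1]$ be a nonempty finite union of closed intervals and points. Let $N_J$ be the complement in $N$ of the cones from the apexes over $J$, and put
\[ N_\flat=N_{[0,1]},\qquad G_J=G(N-S)\cap\HH_c(N_J). \]
The inclusion $N_J\subset N$ is an equivalence if $J$ is connected. So is $N_J\subset N_{J'}$ if $J'\subset J$ is bijective on components. By Lemma~\ref{ext}\,(1),
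\begin{equation}\label{comp}
G_J/G(N_J)=\ker\big(\pi_0\HH_c(N_J)\to\pi_0\HH_c(N-S)\big).
\end{equation}
This group does not depend on the volume, and it is trivial for connected $J$.

Suppose $J$ has $r+1$ components. Slide $r$ legs of each cone along the remaining leg to the boundary. They become proper arcs, which are unknotted by general position. Thus $N_J$ is homeomorphic to the complement $N'\in\NN$ of $r|S|$ vertical lines in $N$, and the two inclusions in $N$ are isotopic. The homeomorphism can be chosen to be the identity for $x_1\ge a$ and, by (F1), to preserve $\mu$.

\begin{proposition}\label{plus}
For any family $(N_t,S_t)$, the map $\prod BG(N_t^\infty-S_t)\to\prod Z(N_t^\infty-S_t)$ is a homology equivalence.
\end{proposition}

\begin{proof}
All volumes are infinite in this proof. Let $Z_J$ be the plus construction of $BG_J$ with respect to $G(N_J)$. The fiber of $BG_J\to Z_J$ is $\Phi(N_J)$. So products of these maps are homology equivalences by Proposition~\ref{displace}. If $J'\subset J$ is bijective on components, then $Z_J\simeq Z_{J'}$ by Lemma~\ref{ext}\,(3) and \eqref{comp}.

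(1) We assemble the $Z_J$ into a simplicial space. Let $\mathcal P_r$ be the poset of sequences $(J_0,\dots,J_r)$ of nondegenerate closed intervals with $J_i=J_{i+1}$ or $J_i<J_{i+1}$ for each $i$, ordered by termwise reverse inclusion. Deleting and repeating terms makes
\[ Z_r=\hocolim_{\mathcal P_r}Z_{J_0\cup\dots\cup J_r}\qquad\text{(pointed homotopy colimit)} \]
a simplicial pointed space over $Z(N-S)$.

Consider the strictly increasing sequences contained termwise in a given sequence. Their open boxes cover the convex set $\{t_0<\dots<t_r\}\cap\prod\operatorname{Int}J_i$ and are closed under nonempty intersections. So they form a contractible poset. Hence the strictly increasing sequences are homotopy cofinal in $\mathcal P_r$, and for the same reason they form a contractible poset. It follows that $Z_r\simeq Z_J$ for any $J$ with $r+1$ components. In particular, $Z_r$ is connected and $Z_0$ is simply connected.

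(2) Fix disjoint intervals $J_1<\dots<J_m$ and put $J_A=\bigcup_{i\in A}J_i$. By (1), the diagram $A\mapsto Z_{J_A}$ is equivalent to $A\mapsto Z_{|A|-1}$. Therefore $\hocolim_{A\ne\emptyset}Z_{J_A}\to|Z_\bullet|$ is $(m-1)$-connected \cite[Lemma 1.2.4.17]{Lu}. Replacing the intervals by their midpoints does not change the homotopy type of the diagram, and then Lemma~\ref{cube} applies in $N-S$. Letting $m\to\infty$, we see that $|Z_\bullet|\to Z(N-S)$ is a homology equivalence. Both spaces are simply connected, so it is a homotopy equivalence.

(3) The same argument for products identifies $H_*(\prod BG(N_t-S_t))$ with $H_*|\prod_tZ_{t,\bullet}|$. A simplicial pointed connected space has a natural first quadrant spectral sequence $\pi_p\pi_qZ_\bullet\Rightarrow\pi_{p+q}|Z_\bullet|$ \cite[Theorem B.5]{BF}. Since products are exact, $|\prod_tZ_{t,\bullet}|\simeq\prod_t|Z_{t,\bullet}|$.
\end{proof}

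For a product of groups defined for the volumes $a_t$ and $\infty$, let $H_q^\rel$ denote the relative homology of the resulting pair.

\begin{proposition}\label{gain}
Assume $S(k)$. For any family $(N_t,S_t,a_t)$, the map
\[ H_q^\rel\Big(\prod G(N_{t,\flat})\Big)\longrightarrow H_q^\rel\Big(\prod G(N_t-S_t)\Big) \]
is bijective for $q\le k+2$. Both sides vanish for $q\le k$.
\end{proposition}

\begin{proof}
We omit the products and the index $t$, and write $Y(N)=H^\rel_{k+1}(G(N))$. For $m\ge k+5$, Lemma~\ref{cube} gives a spectral sequence
\[ E^1_{p,q}=\bigoplus_{|A|=p+1}H_q^\rel(G_A) \]
which computes the relative homology of the ambient group through degree $k+2$. Suppose the complement $N'$ which defines $G_A$ lies in $\NN$. As in \eqref{comp}, the quotient $G_A/G(N')$ is independent of the volume. So $S(k)$ and the Hochschild--Serre spectral sequence give the following:
\begin{itemize}
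\item[$(*)$] $H^\rel_q(G_A)=0$ for $q\le k$, and $Y(N')\to H_{k+1}^\rel(G_A)$ is onto.
\end{itemize}

(1) Let $N=M\times(0,1)$ and $N'=(M-P)\times(0,1)$ with $P$ finite. We claim that $Y(N')\to Y(N)$ is bijective. Choose disjoint thin solid cones in $M$ from the points of $P$ to the face $x_1=0$, and $m$ distinct rays in each cone. Let $\sigma_i\subset N'$ be the union of the $i$-th open rays times $(0,1)$. Let $N''$ be the complement of the cones times $(0,1)$.

The complements in $N'$ of unions of the $\sigma_i$ lie in $\NN$. By $(*)$, the group $Y(N')$ is generated by the images of the $Y(N'-\sigma_i)$. The inclusions $N''\subset N'-\sigma_i\subset N$ are equivalences. So $Y(N'')\to Y(N')$ is onto, while its composite with $Y(N')\to Y(N)$ is bijective. This proves the claim.

(2) Now use the spectral sequence in $N-S$, with $\sigma_i$ the union of the open rays over the $i$-th of $m$ points of $[0,1]$. By $(*)$ and (1), each $H_{k+1}^\rel(G_A)$ maps isomorphically to $Y(N)$. So the row $q=k+1$ is the chain complex of a simplex with constant coefficients, and the lower rows vanish. Hence $H_q^\rel(G(N-S))$ is generated by the terms with $p=0$ when $q\le k+2$. Each $H_q^\rel(G_{\{i\}})$ is the isomorphic image of $H_q^\rel(G(N_\flat))$. This proves surjectivity. Injectivity holds because $N_\flat\subset N$ is an equivalence.
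\end{proof}

\subsection{Dependence on the holes}

Suppose $N\in\NN$ has any volume, $Q$ is a closed box, and $Q_s$ $(s\in S)$ are finitely many disjoint $\mu$-embedded copies of $Q$ in $N$. We call them \emph{holes} and put $\Omega=N-\bigcup Q_s$. By collapsing the holes and using (F1), we identify $\Omega$ with a punctured manifold of the same volume. So Section~4.2 applies to $\Omega$ and defines $\Omega_\flat\subset\Omega$.

Let $\pi$ be the fundamental group of the topological group of orientation-preserving homeomorphisms of $\R^n$. It is abelian.

\begin{lemma}\label{twist}
\begin{itemize}
\item[(1)] We have $(G(N)\cap\HH_c(\Omega))/G(\Omega)\cong\pi^S$. Each class is represented by twists supported in arbitrarily thin collars of the holes. In particular, this group acts trivially on $H_*Z(\Omega)$ and $\pi_*Z(\Omega)$.
\item[(2)] If the embeddings in Lemma~\ref{ext}\,{\rm(2)} have images in $\Omega$, then $g$ can be chosen in $G(\Omega)$.
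\end{itemize}
\end{lemma}

\begin{proof}
(1) The space of embeddings of the holes is the framed configuration space of $N$, up to weak equivalence. Its fundamental group is $\pi^S$. Loops in $\HH_c(N)$ map trivially to this group, because the holes can be moved off their support. The isotopy extension theorem gives the stated quotient. A loop of frames at a hole is realized in a collar of that hole, and Lemma~\ref{ext}\,(1) makes the resulting twist preserve $\mu$. A twist in a thin enough collar commutes with any given finite subset of $G(\Omega)$.

(2) The holes and their images under $g$ lie in the connected set $N-e_1(C)$. Correct $g$ there so that it fixes a neighborhood of the holes, and then correct it by twists.
\end{proof}

Now let the volume be infinite and fix $q\ge2$. For $I\subset S$ put $F(I)=\pi_qZ(N-\bigcup_{s\in I}Q_s)$. Filling in holes gives maps $r_I:F(S)\to F(I)$. Put
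\[ F^d(S)=\bigcap_{|I|<d}\ker r_I. \]
By Lemmas~\ref{ext}\,(2) and~\ref{twist}\,(1), a bijection between two sets of holes induces a canonical isomorphism of these groups. So $A_d=F^d(\{1,\dots,d\})$ is a $\Sym(d)$-module which depends only on $N$, $Q$ and $q$.

For any $\Sym(d)$-module $A$, let $A\langle S\rangle$ denote the group of equivariant functions $S^d\to A$ which vanish on tuples with a repeated entry.

\begin{lemma}\label{poly}
The maps $r_I$ with $|I|=d$ induce an isomorphism $F^d(S)/F^{d+1}(S)\cong A_d\langle S\rangle$. There is a number $d(q)$, depending only on $q$, such that $F^d(S)=0$ for $d>d(q)$. The subgroup $F^1(S)$ is a complement to the image of $\pi_qZ(\Omega_\flat)$.
\end{lemma}

\begin{proof}
Join the holes to the end of $N$ by disjoint rays $\sigma_s\subset\Omega$. For $I\subset S$ remove from $N$ the holes not in $I$ together with their rays. By (F1) there is a $\mu$-embedding $j_I$ of $N$ onto what remains, isotopic to the identity rel a neighborhood of the holes in $I$. It induces a self-map $e_I$ of $Z(\Omega)$.

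The embeddings $j_Ij_{I'}$ and $j_{I\cap I'}$ are isotopic rel the holes in $I\cap I'$, and both miss the other holes. As in Lemma~\ref{twist}\,(2), they differ on each core by an element of $G(\Omega)$. Hence $e_Ie_{I'}$ and $e_{I\cap I'}$ are homotopic on finite subcomplexes.

Any abelian group with such commuting idempotents, $e_S$ being the identity, is the direct sum over $I\subset S$ of the images of $\sum_{I'\subset I}(-1)^{|I-I'|}e_{I'}$. Say that it has \emph{degree at most $d$} if the summands with $|I|>d$ vanish. On $F(S)$ we have $r_Ie_I=r_I$, and $r_I$ maps $e_IF(S)$ isomorphically onto $F(I)$. Thus the summand indexed by $I$ is $F^{|I|}(I)$, and $F^d(S)$ is the sum of those with $|I|\ge d$. This proves the first and last assertions.

Apply Lemma~\ref{cube} to the rays $\sigma_s$. The group $H_i(G_A)$ maps isomorphically onto $e_{S-A}H_i(G(\Omega))$. So the relative homology of the map in that lemma is the summand of $H_*(G(\Omega))$ indexed by $S$. This summand therefore vanishes in degrees $i<|S|$. Applying this to all subsets of $S$, we see that $H_iZ(\Omega)$ has degree at most $i$.

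Bounds on the degree are preserved by subquotients and extensions. If $V$ and $V'$ have degrees at most $d$ and $d'$, then $H_s(K(V,i);V')$ has degree at most $sd+d'$, by the K\"unneth formula. Let $Z_{\le i}$ be the Postnikov sections of $Z(\Omega)$. The Serre spectral sequence and the exact sequences
\[ H_{i+2}(Z_{\le i})\to\pi_{i+1}Z(\Omega)\to H_{i+1}Z(\Omega) \]
now bound the degree of each homotopy group, by induction on $i$.
\end{proof}

\section{Acyclicity theorem for groups of tree automorphisms}

In this section all objects are internal, except for the unions, colimits and quotients explicitly formed from them. The letter $m$, called the \emph{depth}, is always standard. Put $a(0)=a$ and $a(m+1)=a(m)!$.

\subsection{Scales and homogeneous data}

A \emph{scale} is a sequence of integers $c_j\le a_j\le b_j\le c_{j+1}$ $(j\ge1)$ with $a_1\ge3$ and $b_j\ge a_j(m)$ for every standard $m$. Let $X$ be the space of strings with one digit in $\{1,\dots,i\}$ at each position $i\in\bigcup_j(c_j,b_j]$. It carries the uniform product measure. An \emph{$i$-prefix} consists of the digits in positions at most $i$, and we identify it with its cylinder set.

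At depth $m$, the digits of the $j$-th block $(c_j,b_j]$ in positions at most $a_j(m)$ are \emph{active}, and the others are \emph{passive}. Let $K_m$ be the group of transformations of $X$ which fix the passive digits and apply to the string of active digits of block $j$ a permutation depending on the earlier blocks. Put $K=\bigcup_mK_m$.

A \emph{datum} of depth $m$ is a sequence $\varphi=(\varphi_j)$, where $\varphi_j$ is a function of the $a_j(m)$-prefix. It is a \emph{coloring} if it depends only on the active digits. It is \emph{homogeneous} if, for each $j$, the conditional law of $\varphi_j$ given the earlier blocks depends only on the values of $\varphi_1,\dots,\varphi_{j-1}$. Let $K(c)\subset K$ be the stabilizer of a coloring $c$.

Two functions on a finite set with the same distribution differ by a permutation. Applying this block by block, we obtain the following.
\begin{itemize}
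\item[(H1)] Homogeneous data with the same law lie in the same $K$-orbit.
\item[(H2)] The orbit of a homogeneous datum contains a homogeneous coloring. (Fix one function realizing each conditional law.)
\item[(H3)] If $\theta\in K$ preserves a homogeneous coloring $c$ on a closed set, then $\theta$ agrees on that set with an element of $K(c)$.
\end{itemize}

The digit in position $a_j(m+1)$ is independent of the $a_j(m)$-prefix, and its number of values is divisible by every positive integer up to $a_j(m)$. We call it a \emph{fresh digit} when $m$ is large enough for the data at hand.

\begin{theorem}\label{tree}
The group $K(c)$ is acyclic for every scale and every coloring $c$. So is $\bigcup_m\prod_tK_m(c_t)$ for every internal family of scales and colorings of a common depth.
\end{theorem}

\begin{proof}
Assume that all these groups are acyclic below $q$. The argument is coordinatewise, so we omit $t$. Fix $m$ at least the depth of $c$. We show that $H_q(K_m(c))\to H_q(K(c))$ is zero.

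Write $X=X'\times Y$ according to the active and passive digits at depth $m$. Then $Y$ is the space of the scale $(a_j(m),a_j(m),b_j)$; let $K^Y$ be its group. Regard $X'$ as the boundary of a tree whose levels are the blocks. Let $\Lambda=\varprojlim\Lambda_j$ be the group of tree automorphisms preserving $c$, where the finite group $\Lambda_j$ is its image at level $j$.

Let $D$ be the group of maps $g:Y\to\Lambda$ whose components $g_j:Y\to\Lambda_j$ form a datum on $Y$ of some depth. Let $W=D\rtimes K^Y$ act on $X$ by $(g,\theta)(x,y)=(g(\theta y)x,\theta y)$. Then
\[ K_m(c)\subset D\subset W\subset K(c). \]

The group $W$ acts on $D=W/K^Y$. To a tuple $(g^0,\dots,g^p)$ in $D$ attach the datum $((g^0)^{-1}g^i)_{1\le i\le p}$. Call the tuple a simplex if the data of all its subtuples are homogeneous. This defines a $W$-invariant semi-simplicial set.

Given a standard finite set of simplices, define $h\in D$ by choosing $h_j$ uniformly among the lifts of $h_{j-1}$, by means of a fresh digit. For each vertex $g$ involved, $h_j^{-1}g_j$ is then uniform among the lifts of $h_{j-1}^{-1}g_{j-1}$, conditionally on all preceding digits. So $(h,g^0,\dots,g^p)$ is a simplex, and $h^{-1}g^0$ is Haar distributed and independent of the datum of $(g^0,\dots,g^p)$. In particular the semi-simplicial set is acyclic.

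By (H1) the orbit of a simplex is determined by the law of its datum. Hence the orbit of the cone just constructed depends only on the orbit of its base, and the quotient is acyclic too. The stabilizer of a simplex projects isomorphically to the stabilizer of its datum in $K^Y$. This is acyclic below $q$, by (H2) and the induction hypothesis.

By Lemma~\ref{action}, $H_q(K^Y)\to H_q(W)$ is onto. Therefore the retraction $W\to K^Y$ is injective on $H_q$. It is trivial on $D$, so $H_q(D)\to H_q(W)$ is zero.
\end{proof}

\subsection{Negligible sets}

Fix a positive infinitesimal $\eta$. A number, or a set's measure, is \emph{negligible} if it is at most a standard multiple of $\eta$. A closed subset of $X$ is \emph{large} if its complement has negligible measure.

\begin{defi}
A \emph{type} is a sequence $\tau=(a_j,b_j)_{j\ge1}$ such that $a_1\ge1/\eta$, $b_j\ge a_j(m)$ for every standard $m$, and $a_{j+1}\ge b_j!$.
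\end{defi}

A type defines a scale with $c_j=b_{j-1}$, where $b_0=0$. Fix a type. Let $\K$ be the quotient of $K$ by the elements which are the identity on some large set, and let $\K(c)$ be the image of $K(c)$.

\begin{lemma}\label{Kbar}
The groups $\K(c)$ are acyclic.
\end{lemma}

\begin{proof}
By Theorem~\ref{tree} it suffices to show that the kernel of $K(c)\to\K(c)$ is acyclic. A standard finite subset of it lies in some $K_m(c)$ and fixes a large set $C$ pointwise.

Let $v$ range over the empty prefix and the $b_{j-1}$-prefixes whose $a_{j-1}(m)$-prefix meets $C$. Let $U_v$ be the union of the $a_j(m)$-prefixes which extend $v$ and miss $C$. The $U_v$ are disjoint. Our subset lies in the subgroup of $K(c)$ which preserves each $U_v$ and is the identity elsewhere. This subgroup is contained in the kernel.

It is also a direct factor of a group in Theorem~\ref{tree}. To see this, take the family of scales on the cylinders $v$, each colored by $c$ and by the indicator of $U_v$. So it is acyclic.
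\end{proof}

For a sequence of abelian groups $A_j$, let $U$ be the group of data $u$ with $u_j$ valued in $A_j$, modulo those which vanish on some large set. It is a $\K$-module.

\begin{lemma}\label{labels}
The group $U\rtimes\K$ is acyclic.
\end{lemma}

\begin{proof}
The group acts on $U$. To a tuple $(u^0,\dots,u^p)$ attach the datum $(u^i-u^0)_i$. Call the tuple a simplex if the datum of each subtuple agrees on a large set with a homogeneous datum. By (H2) and (H3) the stabilizers are isomorphic to groups $\K(c)$, and so are acyclic.

Take a standard finite set of simplices and representatives of their vertices. Let $E_j\subset A_j$ be the set of values of the $j$-th components of these representatives. Let $\nu_j$ be the law of $\sum_{x\in E_j}t_xx$, where the $t_x$ are independent and uniform in $\{1,\dots,a_j!\}$. The size of $E_j$ is at most a standard multiple of some $a_j(m)!$. So a function $h_j$ of a fresh digit realizes $\nu_j$.

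Translation by an element of $-E_j$ changes $\nu_j$ by at most $1/a_j!$ in total variation. Let $(u^0,\dots,u^p)$ be one of our simplices, with homogeneous datum $\varphi$. After changing $h_j-u^0_j$ on a set of measure at most $1/a_j!$, we obtain a function $\psi_j$ whose conditional law, given all digits before the fresh one, is exactly $\nu_j$. Since $\sum1/a_j!$ is negligible, the cone $(h,u^0,\dots,u^p)$ is a simplex. Its datum is equivalent to the homogeneous datum $(\varphi,\psi)$, whose law is the product of the law of $\varphi$ and $\prod\nu_j$.

Suppose two of our simplices lie in the same orbit, so that $\varphi'=\varphi\theta$ on a large set for some $\theta\in K$. Let $\psi''$ consist of functions of fresh digits with the laws $\nu_j$. Then $(\varphi',\psi'')$ and $(\varphi\theta,\psi'')$ agree on that set. By (H1), the two cones lie in the same orbit.

Thus every standard finite part of the complex, or of its quotient, can be coned off. Lemma~\ref{action} completes the proof.
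\end{proof}

\subsection{Polynomial coefficients}

A $\K$-module, or a bounded below complex of such, is \emph{null} if the homology of $\K$ with these coefficients vanishes in all degrees, including degree zero. A functor $T$ from an additive category to abelian groups is \emph{reduced} if $T(0)=0$. It is \emph{polynomial} if its cross-effects vanish above some standard degree \cite{EM}.

Let $\mathcal A$ be the additive category of internal sequences of finitely generated free abelian groups. For a large set $C$ and a depth $m$, let $X_j(C,m)$ be the set of $a_j(m)$-prefixes meeting $C$. As $C$ decreases and $m$ increases, the objects $(\Z^{X_j(C,m)})_j$ form a directed system $\LL$ in $\mathcal A$ under pull-back of functions. For a functor $T$ on $\mathcal A$, the colimit $T(\LL)$ is a $\K$-module.

\begin{lemma}\label{functor}
If $T$ is reduced and polynomial, then $T(\LL)$ is null.
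\end{lemma}

\begin{proof}
Let $B_\bullet\LL$ be the bar construction, with $B_p\LL=\LL^p$. For $D\in\mathcal A$, the module $\Hom(D,\LL)$ is the module $U$ with $A_j=\Hom(D_j,\Z)$. So for the reduced part $T$ of the functor $\Z[\Hom(D,-)]$, the complex $T(B_\bullet\LL)$ is the reduced chain complex of $BU$. It is null by Lemmas~\ref{Kbar} and~\ref{labels}. Every reduced functor has a resolution by sums of these functors. Hence $T(B_\bullet\LL)$ is null for every reduced $T$.

Suppose $T$ is the diagonal of a functor which is additive in each of $d\ge1$ variables. By the Eilenberg--Zilber theorem, $T(B_\bullet\LL)$ is equivalent to $T(\LL)$ placed in degree $d$. So $T(\LL)$ is null.

In general we use induction on the degree $d$ of $T$. Let $T_d$ be the diagonal of the $d$-th cross-effect of $T$. Then $T_d(\LL)$ is null, and so are its homotopy orbits under $\Sym(d)$. The sum map $(T_d)_{h\Sym(d)}\to T$ is an equivalence on $d$-th cross-effects, since the $d$-th cross-effect of $T_d$ is induced from the trivial subgroup. So the homology functors of its cone are reduced of degree less than $d$. Their values on $\LL$ are null by induction.
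\end{proof}

For a $b_{j-1}$-prefix $v$, let $S_v\subset X_j(C,m)$ be the set of prefixes extending $v$. Given a standard $d\ge1$ and a sequence of $\Sym(d)$-modules $A_j$, put
\[ V=\colim_{C,m}\ \prod_j\prod_vA_j\langle S_v\rangle, \]
the maps being pull-backs of functions. We call these modules, and their filtered colimits, \emph{basic}.

\begin{theorem}\label{null}
Suppose $V_1,\dots,V_r$ are basic and $\Psi$ is a reduced polynomial functor of $r$ abelian groups which commutes with filtered colimits. Then $\Psi(V_1,\dots,V_r)$ is null.
\end{theorem}

\begin{proof}
We may assume that each $V_i$ has the displayed form. We first resolve $A\langle S\rangle$, naturally in the finite set $S$.

Let $R$ be the ring $\Z^S$, and let $I\subset R^{\otimes d}$ be the ideal of functions vanishing on tuples with a repeated entry. It is a free $\Z\Sym(d)$-module, so the norm map identifies $A\otimes_{\Sym(d)}I$ with $A\langle S\rangle$. The truncated bar complex $\cdots\to R^{\otimes4}\to R^{\otimes3}$ is a projective resolution of the ideal of the diagonal in $R\otimes R$. Extend scalars to $R^{\otimes d}$ along each ordered pair of distinct factors, and tensor all these complexes over $R^{\otimes d}$. The ideals involved are generated by idempotents, so the result is a $\Sym(d)$-equivariant resolution of $I$.

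Tensor it with a free resolution of $\Z$ over $\Sym(d)$ of finite type, and apply $A\otimes_{\Sym(d)}-$. We obtain a natural resolution of $A\langle S\rangle$ by finite sums of groups $A\otimes R^{\otimes l}$ with $l\ge1$. Since $I$ is free, this resolution is split as a complex of abelian groups.

Take the product over $j$ and $v$, and pass to a simplicial resolution by the Dold--Kan correspondence. The group $\prod_j\prod_vA_j\otimes(\Z^{S_v})^{\otimes l}$ is a natural direct summand of $\prod_jA_j\otimes(\Z^{X_j(C,m)})^{\otimes l}$. It consists of the functions supported on tuples with a common $b_{j-1}$-prefix. Thus each $V_i$ has a simplicial resolution whose terms are retracts of modules $T(\LL)$ with $T$ reduced and polynomial.

For each $(C,m)$ the augmentation is a simplicial homotopy equivalence. So it remains an equivalence after applying $\Psi$. This resolves $\Psi(V_1,\dots,V_r)$ by retracts of modules $\Psi(T_1,\dots,T_r)(\LL)$, which are null by Lemma~\ref{functor}.
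\end{proof}

\section{Towers and the proof of the main theorems}

Throughout this section $N=N^1$ is an internal member of $\NN$ whose graph is compressed into $\{x_1<\eta\}$. Put
\[ \G=G(N),\qquad\G_\eta=\bigcup_{l\ \text{standard}}G(N^{l\eta}). \]

\subsection{The poset of towers}

Let $(a,b)$ be a term of a type. Cut a cube of volume $1/a!$ into parallel slabs of volume $1/b!$. Divide these into rows of $R=b!/a(m)!$ consecutive slabs, and number the slabs in a row lexicographically by the strings of digits in positions $(a(m),b]$. Delete the first and last slab of a row. The remaining closed box is the \emph{model room} of depth $m$. Its open slabs are its \emph{chambers}, and the rest of it is its \emph{wall}.

A \emph{room} is a $\mu$-embedding of the model room in $N$. Two rooms are identified if they agree near the wall. Dividing a row into shorter rows \emph{refines} a room into disjoint rooms of greater depth.

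\begin{defi}
A \emph{tower} of type $\tau$ and depth $m$ is a set of rooms which can be indexed by $\bigsqcup_jX_j(C,m)$, for some large set $C$, in the following way.
\begin{itemize}
\item[(i)] The rooms of \emph{level} $j$, indexed by $X_j(C,m)$, are disjoint and belong to $(a_j,b_j)$. Their diameters tend to zero uniformly as $j\to\infty$.
\item[(ii)] A room $u$ of level $j+1$ lies in the room indexed by its $a_j(m)$-prefix, in the chamber numbered by the passive digits of $u$ in block $j$.
\end{itemize}
Two towers of type $\tau$ have the same \emph{germ} if, after refinement, they contain a common tower.
\end{defi}

The \emph{limit set} of a tower consists of the points lying in a room of every level. It is identified with $C$ by a measure-preserving homeomorphism.

Conversely, consider a family of rooms which are disjoint on each level, nested in chambers and of diameters tending to zero. Suppose its limit set has negligible complement. Then the family contains a tower, whose germ is uniquely determined. Indeed, the only obstacle to an indexing is that a chamber, or $N$, may contain more rooms of level $j$ than there are prefixes. By comparing volumes, the excess rooms have total volume at most $2/R_j$, and $\sum2/R_j$ is negligible.

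A germ of type $\tau$ determines a germ for each infinite subsequence of $\tau$, by forgetting levels. This makes the germs of all types into a poset $\mathcal T$, on which $\G$ acts.

For each $(a,b)$, place cubes of volume $1/a!$ on a cubical lattice whose spacing is $1+1/a!$ times their side. The rooms in those cubes which lie in $N\cap\{x_1>\eta\}$ are called \emph{grid rooms}. For a type $\tau$, the cubes of level $j+1$ which meet a wall of level $j$ have total volume $O(b_j!\,(a_{j+1}!)^{-1/n})=O(a_{j+1}^{-2})$. The gaps, the deleted slabs and the part near the boundary also have negligible total volume. So the nested grid rooms define a germ, the \emph{grid germ} of type $\tau$. Grid germs are compatible with forgetting levels.

Let $\Sigma_\tau$ be the stabilizer of the grid germ. The grid rooms of level one which meet $N^{l\eta}$ have negligible volume. Hence $\G_\eta\subset\Sigma_\tau$.

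\begin{lemma}\label{transitive}
Suppose two towers of the same type and depth are indexed by the same large set. Then some $g\in\G$ carries each room of the first to the corresponding room of the second.
\end{lemma}

\begin{proof}
Identify corresponding chambers with the model slab. By (F2) and Lemma~\ref{ext}\,(2), a compactly supported $\mu$-preserving homeomorphism of the slab matches the rooms of the next level. Use it outside these rooms. Treat the first level in the same way with an element of $G(N)$.

These maps agree with the parametrizations near the walls, so they fit together. Since the diameters tend to zero, they extend to a homeomorphism of $N$. It preserves $\mu$ on the limit set as well. It differs from an element of $G(N)$ by a homeomorphism supported in finitely many disjoint balls, so it lies in $\G$.
\end{proof}

\begin{lemma}\label{contract}
The poset $\mathcal T$ and the poset of types are contractible, and $B\G\simeq\hocolim_\tau B\Sigma_\tau$.
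\end{lemma}

\begin{proof}
Take a standard finite subposet of $\mathcal T$, represented by towers $T_1,\dots,T_r$ of a common depth. Let $C_0$ be the intersection of their limit sets. Fix an infinite integer $\nu$. We choose alternately pairs $(a_l,b_l)$ with $b_l=a_l(\nu)$, forming a type $\rho$, and finite intervals of integers $W_l$. A level $(a,b)$ of $T_i$ is \emph{selected} if $a$ lies in some $W_l$.

Having chosen $(a_l,b_l)$, take a compact subset $C_l$ of the union of the chambers of its grid rooms, which misses at most $2^{-l}\eta$ of their volume. Let $W_l$ begin beyond $b_l!$, and so late that every room of a $T_i$ selected by $W_l$ which meets $C_l$ lies in one of these chambers. Let $W_l$ be long enough to select a level of each $T_i$. Then take $a_{l+1}\ge b!$ for all levels $(a,b)$ selected so far, and so large that every grid room for $a_{l+1}$ which meets $C_0$ lies in a chamber of each of these levels.

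The compact set $\bigcap_{l\ge0}C_l$ has negligible complement. Let $T_i'$ be the germ given by the selected levels of $T_i$, and let $T_\rho$ be the grid germ of type $\rho$. The rooms of $T_i'$ and $T_\rho$ which meet this compact set are nested, and they define a germ $T_i'\vee T_\rho$. Both constructions preserve the order, and
\[ T_i\ \ge\ T_i'\ \le\ T_i'\vee T_\rho\ \ge\ T_\rho. \]
So the subposet contracts in $\mathcal T$.

The poset of types is a retract of $\mathcal T$ by means of the grid germs. Any two large sets meet in a large set, so $\G$ is transitive on the germs of each type by Lemma~\ref{transitive}. Hence every chain in $\mathcal T$ is equivalent to a unique chain of grid germs. The Borel construction of $\mathcal T$ is therefore the stated homotopy colimit.
\end{proof}

\subsection{The stabilizer of a tower}

Fix $\tau$ and an indexed tower of grid rooms, and write $\Sigma=\Sigma_\tau$. Let $T$ range over the subtowers of its refinements. These correspond to a cofinal set of pairs $(C,m)$.

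Let $v$ be a chamber of $T$, or the \emph{root} $N$. Let $\Omega_v$ be the complement in $v$ of the rooms of the next level. It is a manifold with holes indexed by $S_v$. The total volume of all the $\Omega_v$ is negligible. Prolonging $N$, or the model slab, by a half-infinite column gives a manifold $\Omega_v^\infty$ with the same holes. Put
\[ P_T=\prod_vG(\Omega_v),\qquad P_T^\infty=\prod_vG(\Omega_v^\infty),\qquad P_T^\flat=\prod_vG(\Omega_{v,\flat})=G_T\times D_T. \]
Here $G_T$ is the factor at the root and $D_T$ is a product of ball groups. Since the diameters tend to zero, $P_T$ is a subgroup of $\G$. Let $P=\bigcup_TP_T$. Then $\G_\eta\subset P$, and $P$ is normal in $\Sigma$.

\begin{lemma}\label{stab}
The group $\Gamma=\Sigma/P$ is an extension of $\K$ by a basic module.
\end{lemma}

\begin{proof}
An element of $\Sigma$ maps one subtower onto another and preserves the numbers of the chambers. The induced map between large sets extends to an element of some $K_m$. This defines a homomorphism $\Sigma\to\K$, which is onto by Lemma~\ref{transitive}.

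Its kernel consists of the elements which are the identity near all walls of some $T$. For fixed $T$, their quotient by $P_T$ is $\prod_v\pi^{S_v}$ by Lemma~\ref{twist}\,(1). A twist around a room becomes the product of the same twists around the rooms which refine it. It becomes trivial when the room is discarded. So the colimit is basic, with $d=1$.
\end{proof}

\begin{proposition}\label{key}
Assume $S(k)$. Then $H_q(\G_\eta)\to H_q(\Sigma)$ is bijective for $q\le k$, and $H_{k+1}(\Sigma)$ is generated by the images of $H_{k+1}(\G_\eta)$ and of the groups $H_{k+1}(D_T)$.
\end{proposition}

\begin{proof}
(1) \emph{The subgroup $\G_\eta$.} By Lemma~\ref{twist}\,(2), the elements of $G_T$ supported in a core are conjugate in $P$ into $\G_\eta$. Likewise, the elements supported in a core of $N^{l\eta}$ are conjugate into some $G_T$. So $H_*(\G_\eta)$ and the groups $H_*(G_T)$ have the same total image in $H_*(P)$.

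The map $H_*(\G_\eta)\to H_*(P)$ is injective. Indeed, project $P_T$ to its root factor, fill the holes with points, and embed the resulting copy of $N$, of negligible volume, in some $N^{l'\eta}$. On a core of $N^{l\eta}$ this is conjugate in $\G_\eta$ to the inclusion, by Lemma~\ref{ext}\,(2).

The group $\Sigma$ acts trivially on the image. For if $g\in\Sigma$, then a core of $N^{l\eta}$ and its image under $g$ both miss the rooms of some $T$. By Lemma~\ref{twist}\,(2), $g$ agrees on this core with an element of $P$. When the groups are perfect, the same three statements hold for the homotopy groups of their plus constructions.

\smallskip
(2) \emph{Comparison with infinite volume.} Filling holes with points shows that $P^\flat_T\to P_T$ is split injective on homology, compatibly in both volumes. Let $\overline H_q(P_T)$ and $\overline H_q(P_T^\infty)$ be the cokernels. By Proposition~\ref{gain},
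\begin{equation}\label{Hbar}
\overline H_q(P_T)\cong\overline H_q(P_T^\infty)\qquad(q\le k+1).
\end{equation}
By Proposition~\ref{plus}, $(BP^\infty_T)^+\simeq\prod_vZ(\Omega_v^\infty)$. So the corresponding cokernel on $\pi_q$ is $\prod_vF^1(S_v)$, in the notation of Lemma~\ref{poly}.

When $T$ is refined or rooms are discarded, each remaining $\Omega_v^\infty$ increases. These inclusions, and the projection away from the discarded $v$, define a $\K$-module
\[ V_q=\colim_T\prod_vF^1(S_v). \]
We describe the maps in this system. Restriction to a set $I'$ of new holes factors through restriction to the set $I$ of old holes containing them. So the filtration $F^d$ is preserved. If $|I'|=d$ and $|I|<d$, then $r_{I'}$ vanishes on the image of $F^d$. If $|I'|=|I|=d$, it is given by a fixed homomorphism between the modules $A_d$ for the two depths. This homomorphism does not depend on which smaller room is taken inside each old one, because any two of them differ by a homeomorphism supported near the old room. By Lemma~\ref{poly}, $V_q$ therefore has a filtration of standard finite length with basic quotients. In particular its coinvariants vanish, by Theorem~\ref{null}.

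\smallskip
(3) \emph{Homotopy groups.} Suppose $k\ge2$. Then $P_T$, $P_T^\flat$ and $\G_\eta$ are perfect, by $S(2)$ and Propositions~\ref{plus} and~\ref{gain}. Put $Z=BP^+$ and $Z'=B\G_\eta^+$.

The maps $\pi_q(BP_T^+)\to\prod_vF^1(S_v)$ are compatible as $T$ varies. Indeed, the factors belonging to discarded chambers become supported in disjoint balls in the new $\Omega_v$. So they are conjugate into $P^\flat$ and contribute zero. We obtain $\Sigma$-equivariant maps $\pi_qZ\to V_q$.

By Proposition~\ref{gain} and the relative Hurewicz theorem, the pairs of plus constructions for $P_T^\flat$ and for $P_T$ have the same relative homotopy groups through degree $k+1$. Hence $\pi_q(BP_T^+)/\pi_q((BP_T^\flat)^+)$ maps to $\prod_vF^1(S_v)$ bijectively for $q\le k$ and surjectively for $q=k+1$. By Lemma~\ref{swindle}, $BD_T^+$ is $k$-connected. Together with (1) this gives exact sequences
\begin{equation}\label{ses}
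0\to\pi_qZ'\to\pi_qZ\to V_q\to0\qquad(q\le k),
\end{equation}
with trivial action on $\pi_qZ'$. The twists act trivially, so these are sequences of $\K$-modules.

By \eqref{Hbar}, the kernel of the surjection $\pi_{k+1}Z\to V_{k+1}$ has Hurewicz image in the subgroup generated by the images of the $H_{k+1}(P^\flat_T)$. Since $V_{k+1}$ has no coinvariants, we obtain:
\begin{itemize}
\item[$(**)$] the image of $\pi_{k+1}Z$ in $H_{k+1}(\Sigma)$ lies in the subgroup generated by the images of the groups $H_{k+1}(P_T^\flat)=H_{k+1}(G_T)\oplus H_{k+1}(D_T)$.
\end{itemize}

\smallskip
(4) \emph{The Postnikov tower.} Still let $k\ge2$. The fiberwise plus construction of $B\Sigma\to B\Gamma$ is a fibration $Z\to E\to B\Gamma$ with $H_*(E)=H_*(\Sigma)$. Let $E_q$ be its fiberwise Postnikov sections and $Z_q'$ the Postnikov sections of $Z'$. For $q\le k$, factor $E_q\to E_{q-1}$ according to \eqref{ses}, adding first the basic layers of $V_q$ and last $\pi_qZ'$. By Lemma~\ref{stab}, $E_k$ is then obtained from $B\K$ by a standard finite number of fibrations with fibers $K(V,i)$, where $V$ is basic or has trivial action.

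Let $\mathcal C$ be the class of modules $\Psi(V_1,\dots,V_r)$ in Theorem~\ref{null}. The group $H_s(K(V,i);M)$ is polynomial in $V$ and additive in $M$, and it commutes with filtered colimits. So it lies in $\mathcal C$ whenever $M$ does. By Theorem~\ref{null} and the Serre spectral sequence, every stage has zero homology with coefficients in $\mathcal C$.

If $V$ is basic, then also $H_s(K(V,i))\in\mathcal C$ for $s>0$. So a step with basic $V$ is a homology equivalence. In particular $E_1=B\Gamma$ is acyclic; this conclusion does not use $k\ge2$.

It follows by induction that $Z_q'\to E_q$ is a homology equivalence for $q\le k$. Indeed, it covers a map from $Z'_{q-1}$ to the stage just before $E_q$, and this map is a homology equivalence. Both fibrations have fiber $K(\pi_qZ',q)$ with trivial action.

This proves the assertion in degrees at most $k$. In degree $k+1$, the group $H_{k+1}(Z')$ maps onto $H_{k+1}(Z_k')\cong H_{k+1}(E_k)$. The kernel of $H_{k+1}(E)\to H_{k+1}(E_k)$ is the image of $\pi_{k+1}Z$. Now use $(**)$ and (1).

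\smallskip
(5) \emph{The cases $k=0,1$.} We have $\overline H_1(P^\infty_T)=0$. So $H_1(P)$ is generated by the groups $H_1(P_T^\flat)$, by \eqref{Hbar}. Since $\Gamma$ is acyclic, this settles $k=0$.

For $k=1$ it shows that $H_1(P)=H_1(\G_\eta)$, with trivial action, and that the product of the factors of $P_T$ other than the root is perfect. By \eqref{Hbar} and the Hurewicz theorem, $\colim_T\overline H_2(P_T)\cong V_2$, with compatibility checked as in (3). This module has no coinvariants. The Hochschild--Serre spectral sequence of $P\to\Sigma\to\Gamma$ gives the assertion.
\end{proof}

\subsection{Balls accumulating on the limit set}

The balls which support $D_T$ have negligible total volume, but they accumulate on a set of almost full volume. So they cannot be conjugated into $\G_\eta$ all at once.

\begin{lemma}\label{balls}
Assume $S(k)$. The image of $H_{k+1}(D_T)$ in $H_{k+1}(\G)$ lies in the image of $H_{k+1}(\G_\eta)$.
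\end{lemma}

\begin{proof}
A class is carried by a product $\prod_tG(\operatorname{Int}D_t)$, with one closed collared ball $D_t\subset\Omega_t$ for each chamber $t$. By Lemmas~\ref{swindle} and~\ref{unif}\,(1), such classes are additive under partitions of the family of balls into two parts.

We select levels $j_1<j_2<\cdots$ and call the root and the chambers of the selected levels \emph{nodes}. They form a tree. For each node $v$ we also choose a cube $R_v\subset\Omega_v$, starting with any cube at the root. Suppose the cubes are chosen on one level. Select the next level so deep that the balls $D_t$ inside the children of each $v$ have total volume less than $\mu(R_v)/2$. Then choose the cubes $R_w$ of the children so small that disjoint translates $R_w'$ of them fit in one half of $R_v$.

When all levels are selected, put in the other half of $R_v$ disjoint $\mu$-embedded copies of the finitely many $D_t$ which lie in a child of $v$ but in no grandchild. Iterating the translations $R_w\to R'_w$, we obtain in each $R_v$ a copy of every $D_t$ lying in a child of $v$. All these copies are disjoint, and their diameters tend to zero.

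Let $y\in H_{k+1}(\G)$ be the class carried by all the copies, and $y_0$ the class carried by those in the root cube. Let $x$ be the class carried by the original balls which lie in children of the root.

For a node $v$, consider the connected open set obtained from $v$ by removing the rooms two selected levels below it. By Lemma~\ref{ext}\,(2), one $\mu$-preserving homeomorphism supported in this set carries the cubes $R_w'\subset R_v$ to the $R_w$. Another carries the copies in the other half of $R_v$ to their originals. For nodes in generations of the same parity these open sets are disjoint, with diameters tending to zero. So each of the two moves can be made for all these nodes at once by an element of $\G$.

Splitting the copies into these four families gives $y=(y-y_0)+x$. Thus $x=y_0$. The root cube has negligible volume, and so do the finitely many balls not counted in $x$. Both are conjugate into $\G_\eta$ by Lemma~\ref{ext}\,(2).
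\end{proof}

\subsection{Completion of the induction}

\begin{proof}[\bf Proof of Theorem~\ref{volume}]
Assume $S(k)$. We verify condition (iii) of Lemma~\ref{unif}\,(3) in degree $k+1$ for the pairs $(G(N^b),G(N^a))$. Every cycle has compact support, so we may assume that $b$ is finite, and by scaling that $b=1$. By the same lemma it suffices to show that
\[ H_{k+1}(G(N^1),G(N^\varepsilon))=0 \]
for every internal $N\in\NN$ and every internal $\varepsilon\in(0,1)$.

Choose $\eta>0$ with $\eta/\varepsilon$ infinitesimal, so that $\G_\eta\subset G(N^\varepsilon)$. By Lemma~\ref{contract}, the pair $(B\G,B\G_\eta)$ is the homotopy colimit of the pairs $(B\Sigma_\tau,B\G_\eta)$. By Proposition~\ref{key} these pairs have no homology in degrees at most $k$, and their homology in degree $k+1$ is generated by the groups $H_{k+1}(D_T)$. So these groups generate $H_{k+1}(\G,\G_\eta)$. By Lemma~\ref{balls}, $H_{k+1}(\G,\G_\eta)=0$.

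In the exact sequence
\[ H_{k+1}(\G,\G_\eta)\to H_{k+1}(\G,G(N^\varepsilon))\to H_k(G(N^\varepsilon),\G_\eta) \]
the last term vanishes by $S(k)$. Hence the middle term vanishes, and $S(k+1)$ holds.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
By (F1), $\R^n$ with a good Radon measure of total mass $a\in(0,\infty]$ is homeomorphic to $B^a$ by a measure-preserving homeomorphism. So the group in question is a ball group. By Theorem~\ref{volume} and Lemma~\ref{swindle}, all products of ball groups are acyclic.
\end{proof}

\end{document}
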